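\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bF}{\mathbf F}
\newcommand{\bH}{\mathbf H}
\newcommand{\bo}{\mathbf 0}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\op}[1]{\left\|#1\right\|_{\rm op}}
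\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Forms in prime variables and almost orthogonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a non-singular system of $R$ integral forms of degree $d\ge 2$ in $n$ variables. Liu and Zhao obtained an asymptotic formula and a local-global principle for its prime zeros when $n\ge 4^{d+2}d^2R^5$. We give a short proof of their theorem, in which the minor arcs are disposed of by one application of the Cotlar--Stein lemma. The proof requires only $n\ge 2^{d+2}dR(R+1)$.
\end{abstract}

\maketitle

\section{Introduction}

The circle method counts the integer zeros of a system of forms once there are enough variables. For $R$ forms of degree $d$, Birch \cite{Birch} showed that it suffices for a certain singular locus to have codimension greater than $2^{d-1}(d-1)R(R+1)$. His argument rests on Weyl differencing, which cannot be used directly when the variables are primes. Diagonal equations in primes were treated by Vinogradov and Hua (see \cite{Hua}), but general systems were first reached by Cook and Magyar \cite{CM}, with a number of variables of tower type in $d$. Bounds exponential in $d$ were then found by Yamagishi \cite{Yam} for one form, and by Liu and Zhao \cite{LZ} for systems. The purpose of this paper is to give a simple proof of the theorem of Liu and Zhao.

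Let $\bF=(F_1,\ldots,F_R)$, where $F_1,\ldots,F_R\in\Z[x_1,\ldots,x_n]$ are forms of degree $d\ge 2$. Writing $\PP$ for the set of primes, we put
\[
V=\{\bx\in\C^n:\ \bF(\bx)=\bo\}\quad\text{and}\quad V(\PP)=V\cap\PP^n.
\]
The system $\bF$ is called non-singular if its Jacobian matrix has rank $R$ at all points of $V$ other than the origin.

\begin{theorem}\label{thm1}
Let $\bF$ be a non-singular system of $R$ forms of degree $d\ge 2$ in $n$ variables, where
\begin{equation}\label{ncond}
n\ge 2^{d+2}dR(R+1).
\end{equation}
Assume that

(i) for each prime $p$, the system has a non-singular zero in $(\Z_p^\times)^n$, and

(ii) the system has a non-singular real zero in $(0,1)^n$.

\noindent Then $V(\PP)$ is Zariski dense in $V$.
\end{theorem}

Theorem 1.1 of \cite{LZ} is the same statement under the stronger hypothesis $n\ge 4^{d+2}d^2R^5$. The bound \eqref{ncond} is at most $16$ times the quantity in Birch's theorem. The method of \cite{LZ} has been extended to differing degrees by Liu and Xie \cite{LX1,LX2}. For $R=1$ and $d\ge 4$, Diao and Yamagishi \cite{DY} lowered the number of variables to $24d^42^d$, by combining the mean value estimate of \cite{LZ} with Vinogradov's mean value theorem and enlarged major arcs.

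Theorem \ref{thm1} comes from an asymptotic formula. Fix a box $\mathfrak B=\prod_{j=1}^n(b_j',b_j'']$ with $0<b_j'<b_j''<1$, and let
\[
N_{\bF}(P)=\sum_{\substack{\bx\in P\mathfrak B\\ \bF(\bx)=\bo}}\Lambda(x_1)\cdots\Lambda(x_n),
\]
where $\Lambda$ is the von Mangoldt function. Let $N^\ast_{\bF}(P)$ be the part of this sum with $\bx\in\PP^n$. The next result contains Theorem 1.2 of \cite{LZ}.

\begin{theorem}\label{thm2}
Let $\bF$ be a non-singular system of $R$ forms of degree $d\ge 2$ in $n$ variables, and assume \eqref{ncond}. Then for every fixed $A>0$,
\[
N_{\bF}(P)=\mathfrak S^\ast_{\bF}\mathfrak I_{\bF}P^{n-Rd}+O\big(P^{n-Rd}(\log P)^{-A}\big),
\]
with $\mathfrak S^\ast_{\bF}$ and $\mathfrak I_{\bF}$ as in \eqref{defSI}. The same formula holds for $N^\ast_{\bF}(P)$.
\end{theorem}

To prove this, we split the variables as $\bx=(\by,\bz,\bw)$, with $\bw$ short, and regard the exponential sum over $\bw$ as the $(\by,\bz)$ entry of a matrix $K_{\al}$. The minor arcs integral is a bilinear form in the weights of $\by$ and $\bz$, so it is controlled by the operator norm of $\int K_{\al}\,d\al$. This norm does not involve those weights. Birch's estimate for unweighted sums shows that $K_{\al}$ and $K_{\be}$ are almost orthogonal unless $\al-\be$ is close to a rational point with small denominator. The Cotlar--Stein lemma then supplies the whole factor $P^{-Rd}$, and the sum over $\bw$ has only to save a power of $\log P$.

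This is the source of the simplification. In \cite{LZ} the minor arcs are cut into dyadic pieces, and on each piece a loss in the mean value estimate must be paid for by a power saving in exponential sums over primes. That calls for Type I and Type II estimates with explicit exponents, and the product of two Weyl exponents leads to the factor $4^d$. Here the minor arcs are treated all at once, and the classical logarithmic saving is enough.

Several ingredients are due to others. From Liu and Zhao \cite{LZ} we take the division into three blocks, the choice of $\bw$, the system $\bg_1$ in \eqref{defg}, the use of Birch's estimate at a difference of two frequencies, and the separate treatment of pure and mixed monomials. Working with the singular loci of single linear combinations of the forms, which makes the geometry very short, is an idea of Dietmann \cite{Die} and Schindler \cite{Sch}. Green \cite{Green} viewed quadratic exponential sums over primes as matrix coefficients of operators. Closest to our use of operators is the recent work of Wang \cite{Wang} on one form in friable variables, under a rank condition of order $d2^d$. Wang takes high even moments of an operator integrated over the minor arcs, and this is also the mechanism of the Cotlar--Stein lemma. That argument has two cases, according to whether or not the restrictions of the form to two blocks of variables both have large rank. Our estimate \eqref{orth} holds however the variables outside $\bw$ are halved, so no such cases arise.

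No result of \cite{LZ} or \cite{Wang} is used. Apart from elementary facts, we quote a lemma of Davenport from the geometry of numbers, the Vinogradov--Hua estimate for a sum over one prime variable, and the Siegel--Walfisz theorem.

Section 2 fixes notation and Section 3 proves the version of Birch's estimate that we need. The main step is in Section 4. The sum over $\bw$ is bounded in Section 5, and the minor arcs are completed in Section 6. Section 7 concerns the local factors, and the theorems are deduced in Section 8.

\section{Notations}

We put $e(z)=e^{2\pi iz}$, $\T=\R/\Z$ and $L=\log P$. Except in Section 3, $P$ is large. For a real vector $\al$, we write $|\al|$ for its maximum norm and $\|\al\|$ for its distance in that norm from the nearest integer vector. The Euclidean operator norm of a complex matrix $K$ is $\op{K}$, and $K^\ast$ is the conjugate transpose. Recall that $\op{K}^2$ is at most the sum of the squared moduli of the entries of $K$. A box is a product of intervals. Implied constants may depend on the systems of forms in question, on $\mathfrak B$, and on fixed exponents such as $A$, $B$ and $\varepsilon$.

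Let $\lambda_j$ be the restriction of $\Lambda$ to $(b_j'P,b_j''P]$. When dealing with $N_{\bF}^\ast(P)$ we restrict it further to the primes; everything below applies to both choices. If $\by$ consists of some of the coordinates of $\bx$, then $\lambda(\by)$ is the product of the corresponding $\lambda_j(x_j)$. Our task is to evaluate the integral over $\T^R$ of
\[
S(\al)=\sum_{\bx}\lambda(\bx)e\big(\al\cdot\bF(\bx)\big).
\]

The height of a real vector $\al$, of any dimension, is
\[
\hgt(\al)=\hgt_P(\al)=\min_{q\in\N}\max\big(q,\ P^d\|q\al\|\big).
\]
The major and minor arcs are
\[
\mathfrak M(Q)=\{\al\in\T^R:\ \hgt(\al)\le Q\}\quad\text{and}\quad \mathfrak m(Q)=\T^R\setminus\mathfrak M(Q).
\]
Multiplication by $q$ preserves measure on $\T^R$, so $\mathfrak M(Q)$ has measure at most $Q(2QP^{-d})^R$. Summing over $Q=2,4,8,\ldots$ gives
\begin{equation}\label{htint}
\int_{\T^R}\hgt(\al)^{-\sigma}\,d\al\ll P^{-Rd}\quad\text{for fixed }\sigma>R+1.
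\end{equation}

For a form $f$ in $k$ variables let $\Sing(f)=\{\bx\in\C^k:\nabla f(\bx)=\bo\}$. For a system $\bff$ of $r$ integral forms of degree $d$ in $k$ variables, put
\[
\rho(\bff)=k-\max_{\bc\in\R^r\setminus\{\bo\}}\dim\Sing(\bc\cdot\bff)\quad\text{and}\quad
\kappa(\bff)=\frac{\rho(\bff)}{2^{d-1}(d-1)r}.
\]
Thus $\kappa(\bff)>0$ exactly when the forms are linearly independent.

By a cone we mean the set of common complex zeros of some homogeneous polynomials of positive degree. We use two standard facts. First, each further such equation lowers the dimension of a cone by at most one \cite[Chapter I, Proposition 7.1]{Har}. Second, for $X\ge1$ a cone of dimension $D$ has $O(X^D)$ integer points of norm at most $X$, with a constant depending only on the number of variables and on the number and degrees of the equations (see \cite[Lemma 3.1]{Birch}).

\section{Classical lemmas of Davenport and Birch}

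We begin with Davenport's shrinking lemma. It is \cite[Lemma 12.6]{Dav} with $a=(U/\eta)^{1/2}$, $Z_2=(U\eta)^{1/2}$ and $Z_1=\theta Z_2$.

\begin{lemma}\label{shrink}
Let $M$ be a real symmetric $k\times k$ matrix, and let $U>1$, $0<\eta\le U^{-1}$ and $0<\theta\le1$. Then
\[
\#\{\bx\in\Z^k:|\bx|<U,\ \|M\bx\|<\eta\}\ll_k\theta^{-k}\,\#\{\bx\in\Z^k:|\bx|<\theta U,\ \|M\bx\|<\theta\eta\}.
\]
\end{lemma}

The following is Birch's estimate \cite{Birch} in the form given to it in \cite{Die,Sch}. We include the proof because we need a power of $L$ in place of the customary $P^\varepsilon$.

\begin{lemma}\label{weyl}
Let $\bff$ be a system of $r$ integral forms of degree $d\ge2$ in $k$ variables. Let $P\ge2$ and $\al\in\R^r$, let $\mathcal B\subseteq(0,P]^k$ be a box, and let $G$ be a real polynomial of degree less than $d$. Then
\[
\sum_{\bx\in\mathcal B}e\big(\al\cdot\bff(\bx)+G(\bx)\big)\ll P^kL^k\hgt_P(\al)^{-\kappa(\bff)},
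\]
with an implied constant depending only on $\bff$.
\end{lemma}

\begin{proof}
Call the sum $T$. For $\bh=(\bh_1,\ldots,\bh_{d-1})\in\Z^{(d-1)k}$ and $1\le j\le k$, put
\[
\Psi_j(\bh)=(\bh_1\cdot\nabla)\cdots(\bh_{d-1}\cdot\nabla)\frac{\partial\bff}{\partial x_j}\in\Z^r.
\]
As a function of any one $\bh_i$, the vector $\Theta(\bh)=(\al\cdot\Psi_j(\bh))_{1\le j\le k}$ is linear, with a symmetric matrix. Let $N(X,\eta)$ count the $\bh$ with $|\bh|<X$ and $\|\Theta(\bh)\|<\eta$. After $d-1$ Weyl differencing steps the phase is $\Theta(\bh)\cdot\bx$ plus a constant, and therefore
\[
|P^{-k}T|^{2^{d-1}}\ll P^{-dk}\sum_{|\bh|<P}\prod_{j=1}^k\min\big(P,\|\al\cdot\Psi_j(\bh)\|^{-1}\big).
\]
Cut $\T^k$ into half-open cubes of side $1/\lceil P\rceil$. Each cube contains $\Theta(\bh)$ for at most $2^kN(P,P^{-1})$ of these $\bh$, as one sees by fixing $\bh_2,\ldots,\bh_{d-1}$ and subtracting values of $\bh_1$ in the same orthant. Hence the last sum is $O(P^kL^kN(P,P^{-1}))$. For $1\le X\le P$ we apply Lemma \ref{shrink} with $\theta=X/P$ to each $\bh_i$ in turn, and obtain
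\begin{equation}\label{TN}
|P^{-k}T|^{2^{d-1}}\ll L^kX^{-(d-1)k}N(X,X^{d-1}P^{-d}).
\end{equation}

Consider all the vectors $\Psi_j(\bh)$ with $\bh$ counted on the right of \eqref{TN}. If they span $\R^r$, then $r$ of them are the columns of an invertible integer matrix $M$, with entries $O(X^{d-1})$ and $\|\al M\|<X^{d-1}P^{-d}$. On multiplying by the adjugate of $M$, we see that $q=|\det M|\ll X^{(d-1)r}$ satisfies $\|q\al\|\ll X^{(d-1)r}P^{-d}$. So in this case $\hgt(\al)\le CX^{(d-1)r}$, where $C\ge1$ depends only on $\bff$.

Now define $X$ by $2CX^{(d-1)r}=\hgt(\al)$. Dirichlet's theorem gives $q\le P^r$ with $\|q\al\|\le P^{-1}$, so $\hgt(\al)\le P^{(d-1)r}$ and $X\le P$. We may assume $X\ge1$, since otherwise the lemma is trivial. For this $X$ the vectors cannot span $\R^r$. Hence there is a real $\bc\ne\bo$ such that every $\bh$ counted in \eqref{TN} lies on the cone
\[
\bc\cdot\Psi_j(\bh)=0\quad(1\le j\le k).
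\]
The $(d-2)k$ equations $\bh_1=\cdots=\bh_{d-1}$ cut this cone down to a copy of $\Sing(\bc\cdot\bff)$, so its dimension is at most $(d-1)k-\rho(\bff)$. The right side of \eqref{TN} is therefore $O(L^kX^{-\rho(\bff)})$, and the lemma follows.
\end{proof}

\section{An almost orthogonality estimate}

We first recall the Cotlar--Stein lemma (see \cite{Cot} and \cite[Chapter VII]{Stein}) in integral form, with its usual proof.

\begin{lemma}\label{cotlar}
Let $K_{\al}$ be a complex matrix depending continuously on $\al\in\T^R$, and let $\mathfrak n\subseteq\T^R$ be measurable. Suppose that $\gamma\ge0$ is integrable on $\T^R$ and that
\[
\max\big(\op{K_{\al}K_{\be}^\ast},\ \op{K_{\al}^\ast K_{\be}}\big)\le\gamma(\al-\be)^2\quad\text{for all }\al,\be\in\mathfrak n.
\]
Then $K=\int_{\mathfrak n}K_{\al}\,d\al$ satisfies $\op{K}\le\int_{\T^R}\gamma(\al)\,d\al$.
\end{lemma}

\begin{proof}
Let $C=\max_{\al}\op{K_{\al}}$. For each $l\in\N$,
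\[
\op{K}^{2l}=\op{(KK^\ast)^l}\le\int_{\mathfrak n^{2l}}\op{K_{\al_1}K_{\al_2}^\ast\cdots K_{\al_{2l-1}}K_{\al_{2l}}^\ast}\,d\al_1\cdots d\al_{2l}.
\]
We may group the factors in consecutive pairs, or set the first and last aside and group the rest in pairs. The geometric mean of the two resulting bounds for the integrand is $C\prod_{i=1}^{2l-1}\gamma(\al_i-\al_{i+1})$. Thus $\op{K}^{2l}\le C(\int_{\T^R}\gamma)^{2l-1}$. Take $2l$-th roots and let $l\to\infty$.
\end{proof}

Write $\bx=(\by,\bz,\bw)$, where the blocks have $m$, $s$ and $t$ coordinates. We introduce two systems of forms in the $m+s$ variables $(\by,\bz)$, namely
\begin{equation}\label{defg}
\bg_1=\bF(\by,\bz,\bo)-\bF(\by,\bo,\bo)\quad\text{and}\quad \bg_2=\bF(\by,\bz,\bo)-\bF(\bo,\bz,\bo).
\end{equation}
Let $K_{\al}$ be the matrix whose rows and columns are indexed by the integer points $\by\in[1,P]^m$ and $\bz\in[1,P]^s$, with entries
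\begin{equation}\label{defK}
K_{\al}(\by,\bz)=\sum_{\bw}\lambda(\bw)e\big(\al\cdot\bF(\by,\bz,\bw)\big).
\end{equation}

\begin{proposition}\label{prop}
Suppose that $\kappa=\min(\kappa(\bg_1),\kappa(\bg_2))$ exceeds $4(R+1)$, and fix $\delta>0$ with $(1-\delta)\kappa>4(R+1)$. Let $\mathfrak n\subseteq\T^R$ be measurable, and suppose that $|K_{\al}(\by,\bz)|\le\eta P^t$ for all $\al\in\mathfrak n$ and all $\by,\bz$. Then, uniformly in $\mathfrak n$ and $\eta$,
\[
\int_{\mathfrak n}S(\al)\,d\al\ll\eta^\delta P^{n-Rd}L^{2n}.
\]
\end{proposition}

\begin{proof}
Put $k=m+s$. We claim that, for all $\al,\be\in\T^R$,
\begin{equation}\label{orth}
\max\big(\op{K_{\al}K_{\be}^\ast},\ \op{K_{\al}^\ast K_{\be}}\big)\ll P^{k+2t}L^{2n}\hgt(\al-\be)^{-\kappa/2}.
\end{equation}
We have $K_{\al}K_{\be}^\ast=\sum_{\bw,\bw'}\lambda(\bw)\lambda(\bw')E_{\bw,\bw'}$, where
\[
E_{\bw,\bw'}(\by,\by')=\sum_{\bz}e\big(\al\cdot\bF(\by,\bz,\bw)-\be\cdot\bF(\by',\bz,\bw')\big).
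\]
Summing the squared moduli of these entries gives
\[
\op{E_{\bw,\bw'}}^2\le\sum_{\by,\by',\bz,\bz'}e(\Phi),
\]
where
\[
\Phi=\al\cdot\big(\bF(\by,\bz,\bw)-\bF(\by,\bz',\bw)\big)-\be\cdot\big(\bF(\by',\bz,\bw')-\bF(\by',\bz',\bw')\big).
\]
Substitute $\by'=\by+\bh$, and fix one of the $O(P^k)$ pairs $(\bh,\bz')$. Then $(\by,\bz)$ runs over a box, with no weights, and as a polynomial in $(\by,\bz)$ we have
\[
\Phi=(\al-\be)\cdot\bg_1(\by,\bz)+\text{terms of degree less than }d.
\]
Lemma \ref{weyl} now gives $\op{E_{\bw,\bw'}}^2\ll P^{2k}L^k\hgt(\al-\be)^{-\kappa}$. Since $\sum_{\bw}\lambda(\bw)\le(PL)^t$, the bound for $K_{\al}K_{\be}^\ast$ follows. Exchanging $\by$ and $\bz$ replaces $K_{\al}$ by its transpose and $\bg_1$ by $\bg_2$, and so gives the same bound for the complex conjugate of $K_{\al}^\ast K_{\be}$. This proves \eqref{orth}.

For $\al\in\mathfrak n$ the hypothesis gives $\op{K_{\al}}\le\eta P^{t+k/2}$. So for $\al,\be\in\mathfrak n$ the left side of \eqref{orth} is also at most $\eta^2P^{k+2t}$. By taking a weighted geometric mean of the two bounds, we see that Lemma \ref{cotlar} applies with $\gamma(\al)$ a constant multiple of
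\[
\eta^\delta P^{t+k/2}L^n\hgt(\al)^{-(1-\delta)\kappa/4}.
\]
In view of \eqref{htint}, the matrix $K=\int_{\mathfrak n}K_{\al}\,d\al$ satisfies $\op{K}\ll\eta^\delta P^{t+k/2-Rd}L^n$. Finally,
\[
\Big|\int_{\mathfrak n}S(\al)\,d\al\Big|=\Big|\sum_{\by,\bz}\lambda(\by)K(\by,\bz)\lambda(\bz)\Big|\le P^{k/2}L^k\op{K}\ll\eta^\delta P^{n-Rd}L^{2n}.\qedhere
\]
\end{proof}

\section{Exponential sums over primes}

To use Proposition \ref{prop} we must save a power of $L$ in the sum \eqref{defK}. For one variable this is the classical estimate of Vinogradov and Hua \cite[Theorem 10]{Hua}.

\begin{lemma}\label{hua}
For each $\sigma_0>0$ there is $\sigma=\sigma(d,\sigma_0)>0$ with the following property. If $X$ is large, $(a,q)=1$ and $(\log X)^\sigma<q\le X^d(\log X)^{-\sigma}$, then
\[
\sum_{p\le X}e\Big(\frac aq\,p^d+g(p)\Big)\ll_{d,\sigma_0}X(\log X)^{-\sigma_0}
\]
for all real polynomials $g$ of degree less than $d$.
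\end{lemma}

\begin{lemma}\label{entries}
Let $\bH$ be a system of $R$ linearly independent integral forms of degree $d$ in the $t$ variables $\bw$. For each $A>0$ there is $B>0$ such that, for large $P$,
\[
\Big|\sum_{\bw}\lambda(\bw)e\big(\al\cdot\bH(\bw)+G(\bw)\big)\Big|\le P^tL^{-A}
\]
for all $\al\in\mathfrak m(L^B)$ and all real polynomials $G$ of degree less than $d$.
\end{lemma}

\begin{proof}
Write $\Phi$ for the phase and $\mathcal E$ for the sum, and suppose that $|\mathcal E|>P^tL^{-A}$. We must show that $\hgt(\al)\le L^{O(1)}$; here and below the exponent is independent of $\al$, $G$ and $P$. We first show that every coefficient $\beta$ of $\al\cdot\bH$ satisfies $\hgt(\beta)\le L^{O(1)}$.

Suppose that $\beta$ is the coefficient of a pure power $x_j^d$. On fixing the other variables suitably, we find a polynomial $g$ of degree less than $d$ with
\begin{equation}\label{large}
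\Big|\sum_x\lambda_j(x)e\big(\beta x^d+g(x)\big)\Big|>PL^{-A-t}.
\end{equation}
Take $\sigma$ from Lemma \ref{hua} with $\sigma_0=A+t+2$. By Dirichlet's theorem there are coprime $a,q$ with $1\le q\le P^dL^{-\sigma-1}$ and $|q\beta-a|\le L^{\sigma+1}P^{-d}$. If $q>L^{\sigma+1}$, then Lemma \ref{hua} applies for all $X\in[b_j'P,b_j''P]$, and $|\beta-a/q|\le P^{-d}$. We discard the proper prime powers and remove the factor $(\log x)e((\beta-a/q)x^d)$ by partial summation. This bounds the sum in \eqref{large} by $O(PL^{1-\sigma_0})$, a contradiction. Hence $q\le L^{\sigma+1}$, and so $\hgt(\beta)\le L^{\sigma+1}$.

Otherwise we can write $\bw=(u,\bv)$, after reordering, so that the monomial belonging to $\beta$ involves both $u$ and a coordinate of $\bv$. Two applications of Cauchy's inequality give
\[
|\mathcal E|^4\le P^{2t}L^{4t}\sum_{u,\bv,u',\bv'}e\big(\Phi(u,\bv)-\Phi(u',\bv)-\Phi(u,\bv')+\Phi(u',\bv')\big),
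\]
with all coordinates in $[1,P]$. So for some $(u',\bv')$ the sum over $(u,\bv)$ has modulus at least $P^tL^{-4A-4t}$. The part of degree $d$ of its phase is
\[
\al\cdot\big(\bH(u,\bv)-\bH(0,\bv)-\bH(u,\bo)\big)=\be\cdot\bff(u,\bv),
\]
where $\bff$ lists the monomials of degree $d$ involving both $u$ and $\bv$, and $\be$ lists their coefficients in $\al\cdot\bH$. Distinct monomials are linearly independent, so $\kappa(\bff)>0$. Lemma \ref{weyl} therefore gives $\hgt(\beta)\le\hgt(\be)\le L^{O(1)}$.

Since $H_1,\ldots,H_R$ are linearly independent, some $R$ coefficients of $\al\cdot\bH$ make up a vector $\al M$, where $M$ is a fixed integer matrix with $\det M\ne0$. Multiplying together the denominators found for these coefficients, we get $q\le L^{O(1)}$ with $\|q\al M\|\le L^{O(1)}P^{-d}$. Multiplication by the adjugate of $M$ gives $\|q(\det M)\al\|\le L^{O(1)}P^{-d}$, as required.
\end{proof}

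\section{Geometric considerations and the minor arcs estimate}

From now on $\bF$ is non-singular and \eqref{ncond} holds.

\begin{lemma}\label{geom}
We have $\kappa(\bF)>8(R+1)$. Moreover, the variables can be divided into blocks $\by,\bz,\bw$ so that

(i) the forms in the system $\bH(\bw)=\bF(\bo,\bo,\bw)$ are linearly independent, and

(ii) $\kappa(\bg_1)$ and $\kappa(\bg_2)$ both exceed $4(R+1)$.
\end{lemma}

\begin{proof}
Let $\bc\ne\bo$, say with $c_R\ne0$. By Euler's identity, $\bc\cdot\bF$ vanishes on $\Sing(\bc\cdot\bF)$. So a point of $\Sing(\bc\cdot\bF)$ with $F_1=\cdots=F_{R-1}=0$ lies on $V$. The Jacobian matrix has rank less than $R$ there, so the point is the origin. Consequently
\begin{equation}\label{sing}
\dim\Sing(\bc\cdot\bF)\le R-1.
\end{equation}
Thus $\rho(\bF)\ge n-R+1>2^{d+2}(d-1)R(R+1)$, which is the first assertion.

In particular $F_1,\ldots,F_R$ are linearly independent, so there are $R$ monomials whose coefficients in these forms make up an invertible matrix. Let $\bw$ consist of $t=dR$ variables, including all that occur in these monomials. Then (i) holds. Divide the remaining variables in any way into $\by$ and $\bz$ with $m,s\ge(n-t-1)/2$.

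If $(\by,\bz)\in\Sing(\bc\cdot\bg_1)$, then the $s$ partial derivatives of $\bc\cdot\bF$ with respect to $\bz$ vanish at $(\by,\bz,\bo)$. Requiring the other $m+t$ partial derivatives to vanish there too puts this point in $\Sing(\bc\cdot\bF)$. By \eqref{sing} we get $\dim\Sing(\bc\cdot\bg_1)\le m+t+R-1$. Since $2^{d+2}(R+1)\ge3d+2$, it follows from \eqref{ncond} that
\[
\rho(\bg_1)\ge s-t-R+1>\tfrac12\big(n-(3d+2)R\big)\ge2^{d+1}(d-1)R(R+1).
\]
The same argument applies to $\bg_2$, and (ii) follows.
\end{proof}

\begin{lemma}\label{minor}
Let $A>0$. If $B$ is a sufficiently large constant, then
\[
\int_{\mathfrak m(L^B)}S(\al)\,d\al\ll P^{n-Rd}L^{-A}.
\]
\end{lemma}

\begin{proof}
Divide the variables as in Lemma \ref{geom}, and take $\delta$ as in Proposition \ref{prop}. For fixed $\by$ and $\bz$, the phase in \eqref{defK} is $\al\cdot\bH(\bw)$ plus a polynomial in $\bw$ of degree less than $d$. By Lemma \ref{entries}, if $B$ is large then Proposition \ref{prop} applies with $\mathfrak n=\mathfrak m(L^B)$ and $\eta=L^{-(A+2n)/\delta}$.
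\end{proof}

\section{The singular series and the singular integral}

Put
\[
S^\ast(q,\ba)=\sum_{\substack{\bx\bmod q\\(x_1\cdots x_n,q)=1}}e\Big(\frac{\ba\cdot\bF(\bx)}q\Big),\qquad
\mathcal A(q)=\frac1{\phi(q)^n}\sum_{\substack{\ba\bmod q\\(a_1,\ldots,a_R,q)=1}}S^\ast(q,\ba),
\]
where $\phi$ is Euler's function, and let $v(\be)=\int_{\mathfrak B}e(\be\cdot\bF(\bx))\,d\bx$. The singular series and the singular integral are
\begin{equation}\label{defSI}
\mathfrak S^\ast_{\bF}=\sum_{q=1}^\infty\mathcal A(q)\quad\text{and}\quad\mathfrak I_{\bF}=\int_{\R^R}v(\be)\,d\be.
\end{equation}
As in Birch's work, their absolute convergence comes from the estimate for Weyl sums.

\begin{lemma}\label{local}
We have $\mathcal A(q)\ll q^{-3}$ and $v(\be)\ll(1+|\be|)^{-R-1}$.
\end{lemma}

\begin{proof}
Let $q\ge2$ and $(a_1,\ldots,a_R,q)=1$. For $1\le q'<q$ we have $\|q'\ba/q\|\ge1/q$, and hence $\hgt_q(\ba/q)\ge q$. The indicator function of $(x,q)=1$ is
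\[
\sum_{l\mid q}\frac{\mu(l)}l\sum_{b=1}^le(bx/l),
\]
a combination of linear phases whose coefficients have absolute sum $O(q^\varepsilon)$. As $d\ge2$, linear phases may be absorbed into $G$ in Lemma \ref{weyl}. That lemma, with $q$ in place of $P$, gives $S^\ast(q,\ba)\ll q^{n-\kappa(\bF)+\varepsilon}$. Hence $\mathcal A(q)\ll q^{R-\kappa(\bF)+2\varepsilon}\ll q^{-3}$ by Lemma \ref{geom}.

For the second bound we may assume $|\be|\ge2$. Put $X=|\be|^{R+2}$ and $\al=X^{-d}\be$. For $1\le q<|\be|$ we have $|q\al|<1/2$, so that $X^d\|q\al\|=q|\be|$. Thus $\hgt_X(\al)\ge|\be|$. We compare $v(\be)$ with a Riemann sum and use Lemma \ref{weyl} with $X$ in place of $P$, obtaining
\[
v(\be)=X^{-n}\sum_{\bx\in X\mathfrak B}e\big(\al\cdot\bF(\bx)\big)+O(|\be|/X)\ll|\be|^{-\kappa(\bF)+\varepsilon}+|\be|^{-R-1}.
\]
Since $\kappa(\bF)>8(R+1)$, this suffices.
\end{proof}

The positivity of the local factors is standard, and we recall the argument.

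\begin{lemma}\label{positive}
Condition (i) of Theorem \ref{thm1} implies $\mathfrak S^\ast_{\bF}>0$. If $\bF$ has a zero in the interior of $\mathfrak B$, then $\mathfrak I_{\bF}>0$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem $\mathcal A$ is multiplicative, so $\mathfrak S^\ast_{\bF}$ is an absolutely convergent Euler product. By orthogonality its factor at $p$ is
\[
\sum_{j\ge0}\mathcal A(p^j)=\lim_{l\to\infty}p^{lR}\phi(p^l)^{-n}\nu(p^l),
\]
where $\nu(p^l)$ counts the zeros of $\bF$ modulo $p^l$ with unit coordinates. Under (i), Hensel's lemma gives $\nu(p^l)\gg_pp^{l(n-R)}$, so every factor is positive.

By dominated convergence and the Fourier transform of the Fej\'er kernel,
\begin{align*}
\mathfrak I_{\bF}&=\lim_{\eta\to0^+}\int_{\R^R}v(\be)\prod_{i=1}^R\Big(\frac{\sin\pi\eta\beta_i}{\pi\eta\beta_i}\Big)^2d\be\\
&=\lim_{\eta\to0^+}\eta^{-R}\int_{\mathfrak B}\prod_{i=1}^R\max\Big(0,1-\frac{|F_i(\bx)|}\eta\Big)\,d\bx.
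\end{align*}
A zero in the interior of $\mathfrak B$ is non-singular, so near it $F_1,\ldots,F_R$ are part of a system of local coordinates. The set of $\bx\in\mathfrak B$ with $|\bF(\bx)|\le\eta/2$ therefore has measure $\gg\eta^R$, and the limit is positive.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{lemma}\label{major}
Let $Q=L^B$ with $B>0$ fixed. Then
\[
\int_{\mathfrak M(Q)}S(\al)\,d\al=\mathfrak S^\ast_{\bF}\mathfrak I_{\bF}P^{n-Rd}+O(P^{n-Rd}Q^{-1}).
\]
\end{lemma}

\begin{proof}
For large $P$, the set $\mathfrak M(Q)$ is the disjoint union of the boxes
\[
\{\ba/q+\be:\ |\be|\le Q/(qP^d)\},
\]
where $q\le Q$ and $\ba$ runs modulo $q$ with $(a_1,\ldots,a_R,q)=1$. Let $I$ be a subinterval of $(b_j'P,b_j''P]$, and let $C>0$ be fixed. By the Siegel--Walfisz theorem \cite[Chapter 22]{DavM}, uniformly for $q\le Q$,
\[
\sum_{\substack{x\in I\\x\equiv b\bmod q}}\lambda_j(x)=1_{(b,q)=1}\frac{|I|}{\phi(q)}+O(PL^{-C}).
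\]
We sort $\bx$ into residue classes modulo $q$ and apply partial summation in one variable at a time. The first derivatives of $e(\be\cdot\bF(\bx))$ on $P\mathfrak B$ are $O(Q/P)$. So, with $C$ large, we obtain on each of the boxes
\[
S(\ba/q+\be)=\phi(q)^{-n}S^\ast(q,\ba)P^nv(P^d\be)+O(P^nQ^{-R-2}).
\]
As $\mathfrak M(Q)$ has measure $O(Q^{R+1}P^{-Rd})$, integration gives
\[
P^{Rd-n}\int_{\mathfrak M(Q)}S(\al)\,d\al=\sum_{q\le Q}\mathcal A(q)\int_{|\be|\le Q/q}v(\be)\,d\be+O(Q^{-1}).
\]
By Lemma \ref{local}, the inner integral is $\mathfrak I_{\bF}+O(q/Q)$ and $\sum_qq|\mathcal A(q)|$ converges. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By orthogonality, $\int_{\T^R}S(\al)\,d\al$ equals $N_{\bF}(P)$ or $N^\ast_{\bF}(P)$, according to the choice of weights in Section 2. Add the estimates of Lemmas \ref{minor} and \ref{major}, with $B\ge A$ sufficiently large.
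\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Away from the origin, $V$ is smooth of dimension $n-R$. Its irreducible components are cones. Two distinct ones would meet in dimension at least $n-2R>0$, and hence at a smooth point of $V$, which is impossible. So $V$ is irreducible. By (ii), the set $U=V\cap(0,1)^n$ is a non-empty real manifold of dimension $n-R$. It lies in no variety of smaller dimension, and is therefore Zariski dense in $V$.

Let $\boldsymbol\xi\in U$. For every small box $\mathfrak B$ centred at $\boldsymbol\xi$, Theorem \ref{thm2} and Lemma \ref{positive} show that $N^\ast_{\bF}(P)>0$ for all large $P$. So there are $P_l\to\infty$ and $\mathbf p_l\in V(\PP)$ with $\mathbf p_l/P_l\to\boldsymbol\xi$.

Suppose that some polynomial vanishes on $V(\PP)$ but not on all of $V$. Take such a polynomial $G$ of least degree, and let $G_0$ be its homogeneous part of top degree. For $\boldsymbol\xi\in U$ we have
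\[
G_0(\boldsymbol\xi)=\lim_{l\to\infty}P_l^{-\deg G}G(\mathbf p_l)=0,
\]
so $G_0$ vanishes on $V$. Then $G-G_0$ also vanishes on $V(\PP)$ but not on all of $V$, and it has smaller degree. This contradiction proves the theorem.
\end{proof}

\end{document}
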